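\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[centering]{geometry}
\usepackage{tcolorbox}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\inr}[1]{\langle #1 \rangle}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\Rad}{\mathcal{R}}
\newcommand{\Rbar}{\overline{\mathcal{R}}}
\newcommand{\Rseq}{\mathcal{R}^{\rm seq}}
\newcommand{\KL}{{\rm KL}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\begin{document}

\title[Convex versus linear stochastic optimisation]{Is stochastic convex optimisation harder than its linear case?}
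\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study how many samples are needed to minimise the expectation of a random convex function over an arbitrary convex set. The best known dimension-free upper bounds come from online learning and involve sequential Rademacher complexities. The lower bounds come from linear losses and involve the ordinary Rademacher complexities, which may decay like $N^{-1/2}$ while the sequential ones do not decay at all.

We close this gap: in every geometry the lower bound is sharp up to an absolute constant. In particular, learnability in a Banach space is characterised by Rademacher type rather than martingale type. Our upper bound has a subgaussian confidence term even when the gradients have only two moments. Moreover, if the learner is given a bound on the second moment matrix of the gradient at each point, then the limiting gaussian processes of the gradients control the error, up to a logarithmic factor.

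The proofs combine the method of Bartl and Mendelson, in which optimal mean estimators supply the increments of a chaining argument, with averaging over subsamples and an entropic decomposition.
\end{abstract}

\maketitle

\section{Introduction}

A convex function lies above its tangents, and in online learning that is enough to make convex losses exactly as hard as linear ones. One might expect the same when the data are independent. The obvious argument fails, however, because the tangent is taken at a point that was chosen by looking at the sample. Empirical risk minimisation shows that the difficulty is real: on the Euclidean ball its error is dimension-free for linear losses, while for convex losses it can require as many samples as there are dimensions.

The standard remedy is to use each sample point once, as stochastic mirror descent does. That treats independent data as if an adversary had produced them, and the resulting bounds are governed by suprema of martingales. In the classical spaces little is lost. In general the loss can be arbitrarily large, and it was not known whether it reflects the problem or the method.

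\begin{tcolorbox}
We show that it reflects the method. For every convex set and every norm, convex Lipschitz losses can be learned at the same rate as linear ones, up to an absolute constant.
\end{tcolorbox}

We begin with the setting and with what was known.

\subsection{Stochastic convex optimisation}

Let $W$ be a bounded, separable, convex subset of a normed space $E$, and let $Z$ be a random element of a measurable space $\mathcal Z$. A \emph{loss} is a function $f:W\times\mathcal Z\to\R$ that is convex and continuous in its first argument, together with subgradients $g(w,z)\in E^*$:
\begin{equation}\label{eq:subgrad}
f(u,z)\geq f(w,z)+\inr{g(w,z),u-w}\qquad\text{for every } u,w\in W.
\end{equation}
The \emph{risk} $F(w)=\E f(w,Z)$ is assumed to be finite. We denote a minimiser by $w^*$ and the \emph{excess risk} by $\cL(w)=F(w)-F(w^*)$. The learner knows $W$ and $f$, receives independent copies $Z_1,\dots,Z_N$ of $Z$, and has to select $\widehat w\in W$ with a small excess risk.

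The classical question \cite{NY,SSSS} fixes a bounded, centrally symmetric set $K\subset E^*$ and considers all problems whose subgradients lie in $K$. If $K$ is the dual unit ball, these are the $1$-Lipschitz problems. Denote by $\mathcal E_N(W,K)$ the minimax value of $\E\cL(\widehat w)$ in this class. The problem is to determine $\mathcal E_N(W,K)$ from the geometry of $W$ and $K$.

\subsection{The sequential complexities}

Let $(\eps_i)$ be independent symmetric signs.

\begin{definition}
The \emph{sequential Rademacher complexity} of $(W,K)$ is
\[
\Rseq_N=\sup\ \E\sup_{u\in W}\frac1N\sum_{i=1}^N\eps_i\inr{g_i(\eps_1,\dots,\eps_{i-1}),u},
\]
where the first supremum is over all $K$-valued functions $g_1,\dots,g_N$. The \emph{Rademacher complexity} $\Rbar_N$ is defined in the same way, with the $g_i$ restricted to be constant.
\end{definition}

The first parameter is, up to a factor $2$, the optimal regret per round in the online game \cite{RST}, and a suitable mirror descent nearly attains it \cite{SST}. The second is the rate for linear losses and independent data. Hence
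\begin{equation}\label{eq:gap}
c\,\Rbar_N\leq \mathcal E_N(W,K)\leq 2\Rseq_N .
\end{equation}
The comparison of the two sides is a central theme of \cite{Sr}. They essentially agree in the standard examples, and mirror descent is then statistically optimal. The other general upper bound we know of is due to Carmon, Livni and Yehudayoff \cite{CLY}: on the unit ball of a norm on $\R^d$, empirical risk minimisation reaches accuracy $\eps$ once $\Rbar_N\lesssim\eps$ and, up to logarithms, $N\gtrsim d/\eps$. For that procedure the dependence on $d$ is unavoidable \cite{Fe}.

The gap in \eqref{eq:gap} can be very large.

\begin{example}[Unit balls]\label{ex:ball}
Let $W$ and $K$ be the unit balls of a separable Banach space $E$ and of its dual. Then $\Rbar_N\to0$ if and only if $E$ has nontrivial Rademacher type, while $\Rseq_N\to0$ if and only if $E$ has nontrivial martingale type, that is, $E$ is superreflexive (see \cite{Pi,ST}). James \cite{Ja} constructed a nonreflexive space of type $2$. For such a space, \eqref{eq:gap} does not even decide whether learning is possible.
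\end{example}

There is a finite-dimensional version as well. In Section \ref{sec:examples} we give sets in $\R^d$ for which $\Rbar_N\leq5/\sqrt N$ for every $N$, yet $\Rseq_N\geq1/2$ as long as $N\leq cd^{1/4}$.

\subsection{What the linear case suggests}

For a linear loss $f(w,z)=\inr{z,w}$ it suffices to estimate the mean of $Z$ uniformly on $W$, and that task is well understood even for heavy tails. Lugosi and Mendelson \cite{LM} showed that one can attain the Rademacher average of the sample plus a subgaussian term that involves only one-dimensional variances. Bartl and Mendelson \cite{BM1,BM2} showed that, given coarse information on the $L_2$ structure, the Rademacher average may be replaced by its gaussian limit. Their idea is to run Talagrand's generic chaining with an optimal real-valued mean estimator on each link, at a confidence level that matches the number of links.

To formulate the convex analogues, set
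\[
\rho(z_1,\dots,z_n)=\sup_{w_1,\dots,w_n\in W}\ \E_\eps\sup_{u\in W}\sum_{i=1}^n\eps_i\inr{g(w_i,z_i),u}.
\]
The order of the operations matters: the points $w_i$ are selected \emph{before} the signs.

\begin{definition}
Put
\[
\Rad_N=\frac1N\E\rho(Z_1,\dots,Z_N)\qquad\text{and}\qquad
\sigma^2=\sup_{u,v,w\in W}\E\inr{g(w,Z),u-v}^2 .
\]
\end{definition}

For a linear loss, $\Rad_N$ is the usual Rademacher average. If the subgradients lie in $K$, then $\Rad_N\leq\Rbar_N$.

\subsection{The main results}

Our first result requires no information on the distribution.

\begin{tcolorbox}
\begin{theorem}\label{thm:rad}
There is an absolute constant $c$ with the following property. For every $\delta\in(0,1)$ there is a procedure, depending only on $W$, $f$ and $\delta$, whose output satisfies with probability at least $1-\delta$ that
\[
\cL(\widehat w)\leq c\left(\Rad_N+\sigma\sqrt{\frac{\log(2/\delta)}{N}}\right).
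\]
\end{theorem}
\end{tcolorbox}

The first step of its proof, together with a standard lower bound, closes the gap in \eqref{eq:gap} with explicit constants.

\begin{corollary}\label{cor:minimax}
For every $W$, $K$ and $N$,
\[
\tfrac18\,\Rbar_N\leq\mathcal E_N(W,K)\leq 2\,\Rbar_N .
\]
\end{corollary}

\begin{example}[Unit balls, continued]
By Corollary \ref{cor:minimax}, convex $1$-Lipschitz losses on the unit ball of $E$ are learnable if and only if $E$ has nontrivial Rademacher type. On James's space they can be learned from independent data but not online.

If $E$ is a Hilbert space and $\sup_w\|g(w,z)\|\leq\Lambda(z)$, Theorem \ref{thm:rad} gives
\[
\cL(\widehat w)\lesssim\sqrt{\frac{\E\Lambda^2(Z)}{N}}+\sqrt{\frac{\lambda_{\max}\log(2/\delta)}{N}},\qquad \lambda_{\max}=\sup_{w\in W}\big\|\E\, g(w,Z)\otimes g(w,Z)\big\|_{\rm op}.
\]
As in subgaussian mean estimation, $\log(2/\delta)$ is multiplied only by an operator norm.
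\end{example}

When the gradients are heavy-tailed, $\Rad_N$ can be much larger than the central limit theorem suggests. Our second result repairs this, at the price of some information.

\begin{assumption}\label{ass:oracle}
The set $W\subset\R^d$ is compact. The law of $Z$ belongs to a known family $\cP$ that is dominated by a $\sigma$-finite measure, and there are positive semi-definite matrices $\Sigma(w)$ for which
\[
\E_P\inr{g(w,Z),v}^2\leq\inr{\Sigma(w)v,v}\qquad\text{for every } P\in\cP,\ w\in W,\ v\in\R^d .
\]
\end{assumption}

One may take for $\cP$ all the laws that have a density, a finite risk, and satisfy these inequalities. With $G$ denoting a standard gaussian vector, set
\[
\Gamma=\sup_{w\in W}\ \E\sup_{u\in W}\inr{\Sigma(w)^{1/2}G,u}.
\]
Thus $\Gamma/\sqrt N$ is the gaussian rate of the hardest linearisation at a \emph{fixed} point.

\begin{tcolorbox}
\begin{theorem}\label{thm:gauss}
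There is an absolute constant $c$ such that, under Assumption \ref{ass:oracle}, some procedure satisfies for every $P\in\cP$
\[
\E\cL(\widehat w)\leq c\log^{3/2}(2dN)\cdot\frac{\Gamma}{\sqrt N}.
\]
\end{theorem}
\end{tcolorbox}

The point is that $\Sigma(w)$ may depend on $w$ in an arbitrary way. If it is constant, the method of \cite{BM2} estimates $F$ uniformly, and with no logarithm. In general, passing to one matrix that dominates every $\Sigma(w)$ can cost a factor of $\sqrt d$; see Example \ref{ex:caps}.

Both theorems concern sample complexity only. The procedure in Theorem \ref{thm:rad} is explicit but takes exponential time, and the one in Theorem \ref{thm:gauss} comes from a minimax theorem.

\subsection*{Remarks and notation}

The letters $c,c_0,c_1$ denote positive absolute constants, and $a\lesssim b$ means $a\leq cb$. We write $\KL$, $H$ and $I$ for relative entropy, entropy and mutual information. All the suprema we integrate are assumed to be measurable.

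We also assume that $F$ and the empirical risks attain their minima. This is only a matter of notation. The proofs compare with an arbitrary fixed $w^*\in W$, and an empirical minimiser may be replaced by the first near-minimiser in a fixed dense sequence. That changes each estimate by an arbitrarily small amount.

Finally, \eqref{eq:subgrad} places $f(u,z)-f(v,z)$ between $\inr{g(v,z),u-v}$ and $\inr{g(u,z),u-v}$. Therefore, for $u,v\in W$,
\begin{equation}\label{eq:basic}
|F(u)-F(v)|\leq\sigma\qquad\text{and}\qquad \E\big(f(u,Z)-f(v,Z)\big)^2\leq2\sigma^2 .
\end{equation}

\section{Proofs of the main theorems}

Each theorem rests on one main component. Here we state the two components and deduce the theorems from them.

\subsection{A short list of candidates}

The first component reduces $W$ to a finite set whose cardinality matches the confidence level. It is proved in Section \ref{sec:list}.

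\begin{tcolorbox}
\begin{theorem}\label{thm:list}
Let $k\geq1$ and let $n$ be a multiple of $2k$. From $Z_1,\dots,Z_{2n}$ one can construct a set $A\subset W$ with $|A|\leq4^k$ such that, with probability at least $1-6\cdot2^{-k}$,
\[
\min_{a\in A}\cL(a)\leq80\,\Rad_{2n}+24\,\sigma\sqrt{k/n}.
\]
\end{theorem}
\end{tcolorbox}

The set $A$ is then treated like the coarsest level of the chain in \cite{BM1}. We use the following property of the median-of-means (see, e.g., \cite{LMsurvey}).

\begin{theorem}\label{thm:mom}
There are absolute constants $c_0,c_1$ such that for $1\leq t\leq c_0m$ there is a function $\widehat\mu_t:\R^m\to\R$ with the following property. If $Y_1,\dots,Y_m$ are independent copies of $Y\in L_2$, then with probability at least $1-e^{-t}$,
\[
|\widehat\mu_t(Y_1,\dots,Y_m)-\E Y|\leq c_1\sqrt{{\rm Var}(Y)\,t/m}.
\]
\end{theorem}

\begin{proof}[Proof of Theorem \ref{thm:rad}]
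Set $k=\lceil\log_2(7/\delta)\rceil$. By \eqref{eq:basic} we may assume that $N\geq8k\max\{1,1/c_0\}$. Let $n$ be the largest multiple of $2k$ with $n\leq N/4$. Then $n\geq N/8$, and since $N\Rad_N$ is nondecreasing in $N$ by Jensen's inequality, $\Rad_{2n}\leq4\Rad_N$.

Construct $A$ from the first $2n$ observations. For $a,a'\in A$, let $\Delta(a,a')$ be the value of $\widehat\mu_{4k}$ at $(f(a,Z_i)-f(a',Z_i))_{i>2n}$. By \eqref{eq:basic} and the union bound, with probability at least $1-16^ke^{-4k}\geq1-2^{-k}$, for all $a,a'\in A$,
\[
|\Delta(a,a')-(F(a)-F(a'))|\leq\alpha:=4c_1\sigma\sqrt{k/N}.
\]
Let $\widehat w\in A$ minimise $\max_{a'\in A}\Delta(\cdot,a')$, and let $a_0$ minimise $F$ in $A$. On this event,
\[
F(\widehat w)-F(a_0)\leq\Delta(\widehat w,a_0)+\alpha\leq\max_{a'\in A}\Delta(a_0,a')+\alpha\leq2\alpha .
\]
The claim follows from Theorem \ref{thm:list}.
\end{proof}

\subsection{Exchanging advice for data}\label{sec:advice}

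Suppose that Assumption \ref{ass:oracle} holds, and write $F_P$ and $\cL_P$ for the risk and the excess risk under $P$. Let $\pi$ be a probability measure on a finite set $\cP_0\subset\cP$. Draw $P$ according to $\pi$ and then $Z_1,Z_2,\dots$ independently according to $P$. Denote by $\pi_t$ the posterior given $Z_1,\dots,Z_t$.

By \emph{advice} we mean a random point $q$ that is generated from $P$, independently of the sample, by a Markov kernel from $\cP_0$ to a finite subset of $W$. Imagine that the learner may buy advice at the price $\lambda$ per unit of information. The optimal total cost is
\[
V_\lambda(\pi)=\inf_q\big\{\E\cL_P(q)+\lambda I(q;P)\big\}.
\]
For a fixed kernel, the expression in braces is continuous and concave in $\pi$. Hence $V_\lambda$ is upper semicontinuous and concave.

If $\lambda$ is tiny, the learner simply buys the minimiser, and if $\lambda$ is large, advice is useless. The second component, proved in Section \ref{sec:chaining}, connects these extremes: a batch of observations compensates for doubling the price.

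\begin{tcolorbox}
\begin{theorem}\label{thm:link}
There is an absolute constant $c$ such that for every $\pi$, every $\lambda>0$ and every integer $M\geq1$,
\[
\E V_{2\lambda}(\pi_{2M})\leq V_\lambda(\pi)+c\,\frac{\Gamma}{\sqrt M}.
\]
\end{theorem}
\end{tcolorbox}

\begin{proof}[Proof of Theorem \ref{thm:gauss}]
Set $D=\sqrt{2\pi}\,\Gamma$. Restricting the supremum that defines $\Gamma$ to two points shows that $\inr{\Sigma(w)v,v}\leq D^2$ for $v\in W-W$. As in \eqref{eq:basic}, it follows that $0\leq\cL_P\leq D$, so we may assume that $D>0$. It also follows that $|F_P(u)-F_P(v)|\leq D/N$ whenever $u-v\in\frac1N(W-W)$. By the volumetric estimate there is $W_0\subset W$ with $|W_0|\leq(3N)^d$ and $W\subset W_0+\frac1N(W-W)$. Rounding to $W_0$ therefore costs at most $D/N$.

Let $\mu_0$ dominate $\cP$. The randomised procedures with values in $W_0$ form a convex, weak$^*$ compact subset of $L_\infty(\mu_0^{\otimes N})^{W_0}$, on which the expected excess risk under each $P$ is affine and continuous. A randomised output may be replaced by its mean, because $F_P$ is convex. By the minimax theorem it is therefore enough to bound, for every finitely supported prior $\pi$, the Bayes risk
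\[
\E B(\pi_N),\qquad\text{where}\quad B(\pi)=\min_{w\in W_0}\sum_P\pi(P)\cL_P(w).
\]

Set $\lambda_0=D/(Nd\log(3N))$ and $\lambda_s=2^s\lambda_0$. Let $m$ be the smallest integer with $\lambda_m\geq D\sqrt N$, so that $1\leq m\lesssim\log(2dN)$. If $N<2m$, the bound $\cL_P\leq D$ suffices. Otherwise put $M=\lfloor N/(2m)\rfloor$.

Taking as advice a minimiser of $F_P$ in $W_0$, we find that $V_{\lambda_0}(\pi)\leq2D/N$. Applying Theorem \ref{thm:link} $m$ times, each time to the current posterior, gives
\[
\E V_{\lambda_m}(\pi_{2Mm})\leq\frac{2D}N+cm\frac{\Gamma}{\sqrt M}.
\]
It remains to remove the advice. For any prior, let $q'$ have the law of $q$ and be independent of $P$. By Pinsker's inequality,
\[
\E\cL_P(q')\leq\E\cL_P(q)+D\sqrt{I(q;P)/2}\leq\E\cL_P(q)+\lambda_mI(q;P)+\frac{D^2}{8\lambda_m}.
\]
Thus $B\leq V_{\lambda_m}+D/\sqrt N+D/N$. Since $B$ is concave and $2Mm\leq N$, we conclude that $\E B(\pi_N)\lesssim m^{3/2}\Gamma/\sqrt N$.
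\end{proof}

\section{Chaining the mean gradient}\label{sec:chaining}

This section is devoted to the proof of Theorem \ref{thm:link}. The gaussian parameter enters through the following consequence of generic chaining and the majorizing measures theorem \cite{Ta}.

\begin{theorem}\label{thm:MM}
Let $\xi$ be a centred random vector in $\R^d$ that satisfies $\E\exp(\inr{\xi,v})\leq\exp(\inr{\Sigma v,v})$ for every $v\in\R^d$. Then for every bounded $W\subset\R^d$,
\[
\E\sup_{u\in W}\inr{\xi,u}\leq c\,\E\sup_{u\in W}\inr{\Sigma^{1/2}G,u}.
\]
\end{theorem}

We shall apply it to the conditional mean of the gradient given the advice. Under a second moment assumption there is no reason for that vector to be subgaussian at the required scale. We first condition on a small part of the advice, and then obtain subgaussian increments from an optimal mean estimator, as in \cite{BM1}.

\subsection{A decomposition}

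Fix a prior and advice $q$, whose law $\nu$ has finite support $Q\subset W$. For $a\in Q$ let $P_a$ be the law of $Z=Z_1$ given $q=a$. For a probability measure $\mu$ on $Q$ set $P_\mu=\sum_a\mu(a)P_a$. Each $P_\mu$ is a mixture of members of $\cP$, and so satisfies the moment bounds of Assumption \ref{ass:oracle}.

\begin{lemma}\label{lem:decomp}
There is a finitely valued random variable $U$, generated from $q$ by a Markov kernel, such that $I(U;q)\leq M\,I(q;Z)$ and each conditional law $\mu$ of $q$ given $U$ satisfies
\begin{equation}\label{eq:sdpi}
M\,\KL(P_{\mu'}\|P_\mu)\leq\KL(\mu'\|\mu)\qquad\text{for every }\mu'\ll\mu .
\end{equation}
\end{lemma}

\begin{proof}
Let $J(\mu)=\sum_a\mu(a)\KL(P_a\|P_\mu)$ be the mutual information between $q$ and $Z$ when $q$ has law $\mu$. The function $\varphi=MJ-H$ is continuous on the simplex. By Carath\'eodory's theorem and compactness, there is a finite convex combination $\nu=\sum_jp_j\mu_j$, with all $p_j>0$, that minimises $\sum_jp_j\varphi(\mu_j)$ among all such representations of $\nu$. Let $U$ be the index $j$. Comparing with the trivial representation and using that $J\geq0$,
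\[
I(U;q)=H(\nu)-\sum_jp_jH(\mu_j)\leq MJ(\nu)=M\,I(q;Z).
\]

Now fix $\mu=\mu_j$ and $\mu'\ll\mu$. For small $t>0$ we have $\mu=t\mu'+(1-t)\mu''$, where $\mu''\ll\mu$ is a probability measure and $\mu''-\mu=O(t)$. By the chain rule,
\begin{align*}
J(\mu)-tJ(\mu')-(1-t)J(\mu'')&=t\,\KL(P_{\mu'}\|P_\mu)+(1-t)\KL(P_{\mu''}\|P_\mu),\\
H(\mu)-tH(\mu')-(1-t)H(\mu'')&=t\,\KL(\mu'\|\mu)+(1-t)\KL(\mu''\|\mu).
\end{align*}
Minimality gives $\varphi(\mu)\leq t\varphi(\mu')+(1-t)\varphi(\mu'')$. In other words, $M$ times the first line is at most the second. Since $\KL(\mu''\|\mu)=O(t^2)$, \eqref{eq:sdpi} follows by dividing by $t$ and letting $t\to0$.
\end{proof}

\subsection{Subgaussian increments}

Catoni's mean estimator \cite{Ca} is built on the odd function $\psi(x)={\rm sign}(x)\log(1+|x|+x^2/2)$. Because $(1+x+x^2/2)(1-x+x^2/2)\geq1$, for every real $x$,
\begin{equation}\label{eq:catoni}
e^{\psi(x)}\leq1+x+\frac{x^2}2\qquad\text{and}\qquad\psi(x)=-\psi(-x)\geq x-\frac{x^2}2 .
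\end{equation}

\begin{lemma}\label{lem:increments}
Let $\mu$ satisfy \eqref{eq:sdpi} and fix $w\in W$. Set $m_a=\E_{P_a}g(w,Z)$ and $\overline m=\sum_a\mu(a)m_a$. Then
\[
\sum_a\mu(a)\sup_{u\in W}\inr{\overline m-m_a,u}\leq c\,\frac{\Gamma}{\sqrt M}.
\]
\end{lemma}

\begin{proof}
Fix $v\in\R^d$, and set $Y=-\inr{g(w,Z),v}/M$ and $s^2=\inr{\Sigma(w)v,v}/M^2$. For $\mu'\ll\mu$, the second moment of $Y$ is at most $s^2$ under both $P_\mu$ and $P_{\mu'}$. By \eqref{eq:catoni} and the Gibbs variational principle,
\begin{align*}
\E_{P_{\mu'}}Y-\frac{s^2}2\leq\E_{P_{\mu'}}\psi(Y)
&\leq\KL(P_{\mu'}\|P_\mu)+\log\E_{P_\mu}e^{\psi(Y)}\\
&\leq\KL(P_{\mu'}\|P_\mu)+\E_{P_\mu}Y+\frac{s^2}2 .
\end{align*}
Multiplying by $M$ and using \eqref{eq:sdpi},
\[
\sum_a\mu'(a)\inr{\overline m-m_a,v}-\KL(\mu'\|\mu)\leq\frac{\inr{\Sigma(w)v,v}}M .
\]
The supremum of the left-hand side over $\mu'$ equals $\log\sum_a\mu(a)\exp(\inr{\overline m-m_a,v})$. Hence Theorem \ref{thm:MM} applies with $\Sigma=\Sigma(w)/M$.
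\end{proof}

\subsection{Cheaper advice}

Convexity now allows us to keep only the part $U$ of the advice.

\begin{proposition}\label{prop:compress}
For every prior and all advice $q$ there is advice $q'$ with
\[
I(q';P)\leq M\,I(q;Z_1)\qquad\text{and}\qquad\E\cL_P(q')\leq\E\cL_P(q)+c\,\Gamma/\sqrt M .
\]
\end{proposition}

\begin{proof}
Let $U$ be as in Lemma \ref{lem:decomp} and set $q'=\E(q\,|\,U)\in W$. By the data processing inequality, $I(q';P)\leq I(U;q)\leq M\,I(q;Z_1)$.

Condition on a value of $U$. Then $q$ has a law $\mu$ that satisfies \eqref{eq:sdpi}, $q'$ equals the fixed point $w=\sum_a\mu(a)a$, and given $q=a$ the law of $Z$ is still $P_a$. By \eqref{eq:subgrad}, the conditional expectation of $f(q',Z)-f(q,Z)$ is at most
\[
\sum_a\mu(a)\inr{m_a,w-a}=\sum_a\mu(a)\inr{\overline m-m_a,a},
\]
and Lemma \ref{lem:increments} bounds this by $c\,\Gamma/\sqrt M$. Finally, $\E\cL_P(q')-\E\cL_P(q)=\E(f(q',Z)-f(q,Z))$.
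\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:link}]
Fix advice $q$ and let $0\leq t<2M$. Conditionally on $Z_1,\dots,Z_t$, the point $q$ is advice for the prior $\pi_t$. Applying Proposition \ref{prop:compress} conditionally and integrating,
\[
\E V_{2\lambda}(\pi_t)\leq\E\cL_P(q)+c\frac{\Gamma}{\sqrt M}+2\lambda M\,I(q;Z_{t+1}\,|\,Z_1,\dots,Z_t).
\]
The left-hand side is at least $\E V_{2\lambda}(\pi_{2M})$, because $V_{2\lambda}$ is concave and $(\pi_t)$ is a martingale. The $2M$ conditional informations add up to $I(q;Z_1,\dots,Z_{2M})\leq I(q;P)$. Averaging over $t$ therefore gives
\[
\E V_{2\lambda}(\pi_{2M})\leq\E\cL_P(q)+\lambda I(q;P)+c\frac{\Gamma}{\sqrt M},
\]
and it remains to take the infimum over $q$.
\end{proof}

\section{Averaging over subsamples}\label{sec:bagging}

We return to the setting of Theorem \ref{thm:rad}. For a finite sequence $S=(z_1,\dots,z_n)$, let $u(S)\in W$ minimise $\sum_if(\cdot,z_i)$. Ties are broken by a rule that ignores the order of $S$, and $u(\emptyset)$ is a fixed point of $W$. Write $S_I=(z_i)_{i\in I}$, let $S^i$ be $S$ without its $i$-th entry, and set
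\[
b(S)=2^{-n}\sum_{I\subset\{1,\dots,n\}}u(S_I).
\]

We shall see that removing one observation changes $b(S)$ by a first-level Fourier coefficient of a $W$-valued function on the discrete cube. Such coefficients are dual to ordinary Rademacher averages, and that is why no martingale complexity appears.

To deal with heavy tails we also need a truncated estimate. Fix $\tau>0$, let $\phi(y)=\max\{-\tau,\min\{y,\tau\}\}$, and put
\[
\kappa(S)=\sup_{u\in W}\sum_{i=1}^n\big(\inr{g(w^*,z_i),w^*-u}-\tau\big)_+,\qquad\Phi(S)=3\rho(S)+\kappa(S).
\]

\begin{lemma}\label{lem:loo}
For every $S$, the numbers $y_i=f(b(S^i),z_i)-f(w^*,z_i)$ satisfy
\[
\sum_{i=1}^ny_i\leq2\rho(S)\qquad\text{and}\qquad\sum_{i=1}^n\phi(y_i)\leq\Phi(S).
\]
\end{lemma}

\begin{proof}
Let $T=u(S_{\{i:\eps_i=1\}})$ and $h_i=\E\eps_iT$. Then $b(S)=\E T$,
\[
b(S^i)=\E(T\,|\,\eps_i=-1)=b(S)-h_i,\qquad\text{and}\qquad\E(T\,|\,\eps_i=1)=b(S)+h_i .
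\]
For any $w_1,\dots,w_n\in W$ and any fixed signs $s_i$,
\[
\sum_is_i\inr{g(w_i,z_i),h_i}=\E\sum_is_i\eps_i\inr{g(w_i,z_i),T}\leq\rho(S),
\]
because $T\in W$ and $(s_i\eps_i)$ has the law of $(\eps_i)$. Hence
\begin{equation}\label{eq:fourier}
\sum_i|\inr{g(w_i,z_i),h_i}|\leq\rho(S).
\end{equation}

Apply \eqref{eq:subgrad} with $w=b(S^i)$ and $u=T$, and average conditionally on $\eps_i=1$:
\[
y_i\leq\E\big(f(T,z_i)-f(w^*,z_i)\,\big|\,\eps_i=1\big)-2\inr{g(b(S^i),z_i),h_i}.
\]
The first terms on the right add up to
\[
2\,\E\sum_{i:\,\eps_i=1}\big(f(T,z_i)-f(w^*,z_i)\big)\leq0,
\]
since $T$ is an empirical minimiser. The first claim now follows from \eqref{eq:fourier}.

For the second claim, set $g_i^*=g(w^*,z_i)$. By \eqref{eq:subgrad}, $-y_i\leq\inr{g_i^*,w^*-b(S)}+\inr{g_i^*,h_i}$. Using \eqref{eq:fourier} again,
\[
\sum_i(-y_i-\tau)_+\leq\kappa(S)+\rho(S).
\]
It remains to note that $\phi(y)\leq y+(-y-\tau)_+$.
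\end{proof}

\begin{proof}[Proof of the upper bound in Corollary \ref{cor:minimax}]
Apply Lemma \ref{lem:loo} to $S=(Z_1,\dots,Z_{N+1})$. Every $y_i$ has mean $\E\cL(b(Z_1,\dots,Z_N))$, so this mean is at most $2\Rad_{N+1}\leq2\Rbar_{N+1}$. Moreover $\Rbar_{N+1}\leq\Rbar_N$, because an average of $N+1$ terms is the average of its $N+1$ leave-one-out averages.
\end{proof}

\section{Construction of the list}\label{sec:list}

Let us prove Theorem \ref{thm:list}. We may assume that $0<\sigma<\infty$ and $\Rad_{2n}<\infty$. Split $\{1,\dots,2n\}$ into $2k$ blocks of equal size. For every collection $\mathcal J$ of $k$ blocks, let $X_1,\dots,X_n$ be the observations in those blocks, in their original order, and set
\[
a_{\mathcal J}=\frac2n\sum_{t=n/2+1}^nb(X_1,\dots,X_{t-1}).
\]
The set $A$ consists of these $\binom{2k}{k}\leq4^k$ points. The parameters
\[
\tau=\sigma\sqrt{n/k}\qquad\text{and}\qquad\beta=40n\Rad_{2n}+2n\sigma^2/\tau
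\]
are used only in the analysis.

The random variable $\Phi(Z_1,\dots,Z_{2n})$ need not be concentrated. However, its large values are caused by very few observations.

\begin{lemma}\label{lem:outliers}
With probability at least $1-4\cdot2^{-k}$ there is $O\subset\{1,\dots,2n\}$ with $|O|\leq k$ and $\Phi((Z_i)_{i\notin O})\leq\beta$.
\end{lemma}

\begin{proof}
The function $y\mapsto(y-\tau)_+$ is $1$-Lipschitz and bounded by $y^2/(4\tau)$. By symmetrisation and the contraction inequality \cite{LT},
\[
\E\kappa(Z_1,\dots,Z_{2n})\leq2n\frac{\sigma^2}{4\tau}+2\,\E\rho(Z_1,\dots,Z_{2n}).
\]
Hence $\E\Phi(Z_1,\dots,Z_{2n})\leq\beta/4$, and the set $\Omega_0=\{\Phi\leq\beta/2\}\subset\mathcal Z^{2n}$ has probability at least $1/2$.

Talagrand's inequality on control by two points \cite[Theorem 3.1.1]{Ta95} states that for a product measure, outside an event of probability at most $2^{-k}\mathbb P(\Omega_0)^{-2}$, there are $S,S'\in\Omega_0$ such that all but $k$ coordinates of the sample agree with the corresponding coordinate of $S$ or of $S'$. Let $O$ be the set of exceptional coordinates. Both $\rho$ and $\kappa$ are subadditive over disjoint sets of indices, and neither decreases when an entry is added. Therefore $\Phi((Z_i)_{i\notin O})\leq\Phi(S)+\Phi(S')\leq\beta$.
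\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:list}]
For a given $\mathcal J$ and $n/2<t\leq n$, set $b_t=b(X_1,\dots,X_{t-1})$,
\[
v_t=\frac1{2\tau}\phi\big(f(b_t,X_t)-f(w^*,X_t)\big)\in\Big[-\frac12,\frac12\Big],\qquad\text{and}\qquad\Pi_{\mathcal J}=\prod_{t>n/2}(1+v_t).
\]
One should think of $2\tau\log\Pi_{\mathcal J}$ as a Catoni-type estimator of $\sum_t\cL(b_t)$. We show that it is accurate for every $\mathcal J$, and small for one of them.

\vspace{0.5em}\noindent
\emph{Step 1.} Fix $\mathcal J$ and let $\E_t$ denote expectation given $X_1,\dots,X_{t-1}$. We have $\phi(y)\geq y-y^2/(4\tau)$, and $(1+v)^{-1}\leq1-v+2v^2$ for $v\geq-1/2$. Thus, by \eqref{eq:basic},
\[
\E_t\frac1{1+v_t}\leq1-\frac{\cL(b_t)}{2\tau}+\frac{\sigma^2}{4\tau^2}+\frac{\sigma^2}{\tau^2}\leq\exp\Big(-\frac{\cL(b_t)}{2\tau}+\frac{2\sigma^2}{\tau^2}\Big).
\]
It follows that $\Pi_{\mathcal J}^{-1}\exp(\sum_t\cL(b_t)/(2\tau)-n\sigma^2/\tau^2)$ has mean at most $1$. By Markov's inequality and the union bound, with probability at least $1-4^ke^{-3k}\geq1-2^{-k}$, for every $\mathcal J$,
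\begin{equation}\label{eq:forward}
\sum_{t>n/2}\cL(b_t)\leq2\tau\log\Pi_{\mathcal J}+\frac{2n\sigma^2}\tau+6k\tau .
\end{equation}

\vspace{0.5em}\noindent
\emph{Step 2.} We may realise the sample as $Z_i=Z'_{\theta(i)}$, where $Z'_1,\dots,Z'_{2n}$ are independent copies of $Z$ and $\theta$ is an independent uniform permutation. Condition on a realisation of $(Z_i')$ for which there is a set $O$ as in Lemma \ref{lem:outliers}, and on the set $\theta^{-1}(O)$. At least $k$ blocks are disjoint from $\theta^{-1}(O)$; let $\mathcal J$ consist of the first $k$ of them. For this $\mathcal J$ we have $X_t=Z'_{j_t}$, where $j_1,\dots,j_n$ are drawn uniformly without replacement from the complement of $O$. In particular, $\Phi(X_1,\dots,X_t)\leq\beta$ for every $t$.

Let $\cG_t$ be generated by the unordered set $\{j_1,\dots,j_t\}$ and by $j_{t+1},\dots,j_n$. These $\sigma$-algebras decrease with $t$, and $v_{t+1},\dots,v_n$ are $\cG_t$-measurable because $b$ is symmetric. Given $\cG_t$, the index $j_t$ is uniform in $\{j_1,\dots,j_t\}$. Lemma \ref{lem:loo} therefore shows that for $t>n/2$,
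\[
\E(1+v_t\,|\,\cG_t)\leq1+\frac{\beta}{2\tau t}\leq\exp\Big(\frac{\beta}{\tau n}\Big).
\]
Conditioning successively on $\cG_{n/2+1},\dots,\cG_n$ gives $\E\Pi_{\mathcal J}\leq\exp(\beta/(2\tau))$. Hence, with conditional probability at least $1-2^{-k}$,
\begin{equation}\label{eq:backward}
2\tau\log\Pi_{\mathcal J}\leq\beta+2k\tau .
\end{equation}

Altogether, with probability at least $1-6\cdot2^{-k}$ some $\mathcal J$ satisfies both \eqref{eq:forward} and \eqref{eq:backward}. By the convexity of $F$,
\[
\cL(a_{\mathcal J})\leq\frac2n\Big(\beta+\frac{2n\sigma^2}\tau+8k\tau\Big)=80\,\Rad_{2n}+24\,\sigma\sqrt{k/n}.\qedhere
\]
\end{proof}

\section{Additional remarks}

\subsection{Comparison to previous work}

To our knowledge, the order of $\mathcal E_N(W,K)$ was previously known only where the lower bound in \eqref{eq:gap} is matched by online methods or regularisation \cite{NY,SSSS,SST,Sr}, or by a bound for empirical risk minimisation \cite{CLY}. The recent work \cite{YY} on geometry and minimax risk concerns linear objectives.

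High probability bounds under heavy tails are known for clipped first-order methods, see for example \cite{NNTJ,DNPSV}. Those methods are efficient and require only pointwise bounds on centred moments, so Theorem \ref{thm:rad} does not contain them. On the other hand, they rely on a Euclidean or uniformly convex geometry, and their confidence term involves the second moment of the norm of the noise. Note that the second moments in Assumption \ref{ass:oracle} are not centred. With a bound on the covariance alone, the gaussian rate can fail for small $N$ even in mean estimation \cite{ACHLZ}.

Several ideas used here are borrowed. The mechanism of Bartl and Mendelson \cite{BM1,BM2}, namely subgaussian increments from an optimal mean estimator followed by generic chaining, is the source of Lemma \ref{lem:increments}. Theorem \ref{thm:rad} needs only its coarsest level, and Corollary \ref{cor:minimax} needs only Lemma \ref{lem:loo}. Averaging over subsamples is a form of Breiman's bagging \cite{Br}, and Soloff, Barber and Willett \cite{SBW1,SBW2} showed that it stabilises arbitrary algorithms, including vector-valued ones. What Lemma \ref{lem:loo} adds is that the relevant notion of stability is controlled by $\rho$ in every geometry. The use of a forward and a reverse martingale to upgrade a leave-one-out bound follows \cite{ACSZ}. The convex envelope in Lemma \ref{lem:decomp} goes back to \cite{WW}, and its connection with strong data processing inequalities to \cite{AGKN}. Pricing a near-optimal decision by mutual information appears in \cite{RVR}.

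\subsection{The complexity parameters compared}\label{sec:examples}

The following is proved in Appendix \ref{sec:app}.

\begin{proposition}\label{prop:gap}
For every $n$ there are $d\leq cn^4$ and sets $W,K\subset\R^d$ such that $\Rbar_N\leq5/\sqrt N$ for every $N$, and $\Rseq_N\geq1/2$ for every $N\leq n$.
\end{proposition}

For these sets and a small constant accuracy, a bound in terms of $\Rseq_N$ or of the dimension requires at least $cd^{1/4}$ samples. By Corollary \ref{cor:minimax}, a constant number suffices.

The next example shows that Theorem \ref{thm:gauss} follows neither from Theorem \ref{thm:rad} nor from the case of a constant matrix.

\begin{example}\label{ex:caps}
Let $W$ be the Euclidean unit ball, and let $V$ be a set of at least $e^{cd}$ unit vectors whose pairwise inner products are at most $1/2$. The caps $\{w\in W:\inr{v,w}>0.9\}$, $v\in V$, are disjoint. Let $Z$ be uniform on $V$ and
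\[
f(w,z)=\sqrt{|V|}\,(\inr{z,w}-0.9)_+ .
\]
One may take $\Sigma(w)=v\otimes v$ on the cap around $v$, and $\Sigma(w)=0$ outside the caps. Hence $\Gamma\leq1$, whereas $\Rad_N\geq\sqrt{|V|}/N$. If one matrix $\Sigma$ dominates every $\Sigma(w)$, then by Sudakov's inequality
\[
\E\|\Sigma^{1/2}G\|_2\geq\E\max_{v\in V}\inr{G,v}\geq c\sqrt d .
\]
\end{example}

\subsection{Lower bounds}

The arguments are standard and use only linear losses. We include them for completeness.

\begin{proof}[Proof of the lower bound in Corollary \ref{cor:minimax}]
Fix $g_1,\dots,g_{8N}\in K$. Draw signs $(\eps_i)$, let $Z=(j,\eps_j)$ for a uniform index $j$, and set $f(w,Z)=-\eps_j\inr{g_j,w}$. The sample reveals at most $N$ of the signs, and the others are conditionally centred given the output. Hence $\E\sum_i\eps_i\inr{g_i,\widehat w}\leq N\Rbar_N$, and optimising over the $g_i$,
\[
\mathcal E_N(W,K)\geq\frac{8N\Rbar_{8N}-N\Rbar_N}{8N}.
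\]
Now repeat each of $N$ vectors eight times. A sum of eight signs is symmetric and its absolute value has mean at least $2$. By Jensen's inequality, $8N\Rbar_{8N}\geq2N\Rbar_N$, and the claim follows.
\end{proof}

The confidence term in Theorem \ref{thm:rad} is needed already when $W$ is an interval, where one has to determine the sign of a mean.

As for Theorem \ref{thm:gauss}, let $\Sigma(w)=\Sigma$ and $N\geq c_0d$. Consider $f(w,z)=\inr{\Sigma^{1/2}z,w}$ and $Z=x+G/\sqrt2$. Assumption \ref{ass:oracle} holds for $\|x\|_2^2\leq1/2$. Give $x$ the centred gaussian prior with covariance ${\rm Id}/(2N)$. The posterior mean of $x$ then has covariance ${\rm Id}/(4N)$, so the Bayes excess risk is $(1-2^{-1/2})\Gamma/\sqrt{2N}$. The event $\|x\|_2^2>1/2$ has probability at most $2^{d/2}e^{-N/4}$, and the excess risk never exceeds $\sqrt{2\pi}\,\Gamma\|x\|_2$. By the Cauchy--Schwarz inequality, for large $c_0$ this event accounts for less than half of the Bayes risk. Thus in this range the error is at least $c\,\Gamma/\sqrt N$, for every $W$.

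We do not know whether a logarithmic factor is necessary in Theorem \ref{thm:gauss}, nor whether that theorem holds with the additive confidence term of Theorem \ref{thm:rad}.

\appendix
\section{Proof of Proposition \ref{prop:gap}}\label{sec:app}

The idea is to embed the class of thresholds on $2^n$ points in a space of low dimension. Let $(e_s)$ be an orthonormal system indexed by the nonempty strings of signs of length at most $n$. For $t\in\{-1,1\}^n$, let $a_t$ be the sum of $e_s$ over the nonempty prefixes $s$ of $t$.

For a string $v$ of length less than $n$, consider the two one-letter extensions of $v$, together with the strings obtained by flipping the last letter of a nonempty prefix of $v$. Let $b_v$ be the sum of the corresponding vectors $e_s$, each multiplied by the last letter of $s$. Exactly one of these strings is a prefix of $t$. Therefore, with $x(v)=\sum_jv_j2^{-j}$,
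\[
\inr{b_v,a_t}={\rm sign}\big(x(t)-x(v)\big).
\]

There are at most $2^{n+1}$ of these vectors, and their squared norms are at most $n+1$. By the Johnson--Lindenstrauss lemma with distortion of order $n^{-3/2}$, there is a linear map $L$ into $\R^d$, $d\leq cn^4$, that changes each of their inner products by at most $1/(2\sqrt n)$. Set
\[
W={\rm conv}\{La_t\}\qquad\text{and}\qquad K={\rm conv}\{\pm Lb_v\}.
\]

For $N\leq n$, take $g_i(\eps_1,\dots,\eps_{i-1})=Lb_{(\eps_1,\dots,\eps_{i-1})}$ and $u=La_t$, where $t$ extends $(\eps_1,\dots,\eps_N)$. Then $\eps_i\inr{g_i,u}\geq1/2$ for every $i$, and so $\Rseq_N\geq1/2$.

To bound $\Rbar_N$, by convexity and symmetry it suffices to consider $g_i=Lb_{v_i}$ with $x(v_1)\leq\dots\leq x(v_N)$. Put $S_j=\eps_1+\dots+\eps_j$. For every $t$ there is $0\leq j\leq N$ for which $\sum_i\eps_i\inr{b_{v_i},a_t}=2S_j-S_N$. By Doob's inequality, the expected maximum of these sums is at most $4\sqrt N$. The errors introduced by $L$ form $2^n$ vectors in $\R^N$ of norm at most $\sqrt{N/(4n)}$, and contribute at most $\sqrt{N/(4n)}\cdot\sqrt{2n\log2}\leq\sqrt N$. Hence $\Rbar_N\leq5/\sqrt N$. \qed

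\end{document}
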